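# Ovoids of Q(6,q) exist only in characteristic three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the parabolic quadric $Q(6,q)$ has no ovoid when $q$ is a power of a prime $p\ge5$. This was previously known only for $q=p$. It follows that $Q(6,q)$, and equivalently the split Cayley hexagon $H(q)$, has an ovoid if and only if $q$ is a power of $3$. This completes the solution of the existence problem for ovoids of parabolic quadrics.

## 1. Introduction

An *ovoid* of a finite polar space is a set of points meeting every generator in exactly one point. For the parabolic quadrics $Q(2r,q)$, the following is known.

- $Q(4,q)$ always has ovoids. $Q(6,q)$ has ovoids when $q$ is a power of $3$ (Thas [15, 16], Kantor [11]).
- $Q(2r,q)$ has no ovoid if $r\ge3$ and $q$ is even (Thas [16]), or if $r\ge4$ and $q$ is odd (Gunawardena and Moorhouse [10]).
- $Q(6,q)$ has no ovoid for $q=5,7,11$ (O'Keefe and Thas [13]), and more generally for every prime $q>3$ (Ball, Govaerts and Storme [2]).

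The remaining case is $Q(6,p^e)$ with $p\ge5$ and $e\ge2$. To my knowledge it has not been decided for any such order, although there are results for ovoids defined by polynomials of low degree [5]. The proof for prime $q$ uses the fact that every ovoid of $Q(4,q)$ is an elliptic quadric, which fails for every odd non-prime $q$.

**Theorem 1.** *If $p\ge5$ is prime and $e\ge1$, then $Q(6,p^e)$ has no ovoid.*

Thas [16] proved that $H(q)$ has an ovoid if and only if $Q(6,q)$ does. We therefore obtain:

**Corollary.** *For $r\ge2$, the quadric $Q(2r,q)$ has an ovoid if and only if $r=2$, or $r=3$ and $q$ is a power of $3$. The hexagon $H(q)$ has an ovoid if and only if $q$ is a power of $3$.*

Our use of weighted ovoids and quotients parallels that of Gavrilyuk, Metsch and Pavese [9]. They study $m$-ovoids of elliptic quadrics by passing to weighted ovoids, pushing these down to the quotient at a point, and reducing a double count modulo $q+1$. (For weighted ovoids see also [3].) We use $p$-adic weights and reduce a double count modulo $q^2$. This gives one modular equality for each base-$p$ digit (Theorem 9). Pushing these equalities down to the quotient at a suitable point then requires more than the $q^2+1$ available points.

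We use several other existing ideas.

- For two points of an ovoid, the count in Lemma 2 gives the regular two-graph of [10].
- The decomposition of functions by digits follows [4, 6], and the $p$-adic estimates are in the style of [7].
- The final rank bounds are catalecticant and Koszul flattenings [12, 14], which are multiplicative under tensor powers [8].

The only earlier non-existence result needed for Theorem 1 is the case $q=11$.

## 2. Notation and a double count

Throughout, $p\ge5$, $q=p^e$, $k=\overline{\mathbb F}_p$, and
$$n=p-1,\qquad h=\tfrac{p-1}2,\qquad m=\tfrac{p-3}2 .$$
Let $\mathbb Z_q$ be the unramified extension of $\mathbb Z_p$ with residue field $\mathbb F_q$. Write $[t]\in\mathbb Z_q$ for the Teichmüller lift of $t$, and $\chi(t)=[t]^{(q-1)/2}$ for the quadratic character.

Equip $V=\mathbb F_q^7\subset\mathbf V=k^7$ with the form
$$Q=x_1y_1+x_2y_2+x_3y_3+z^2,$$
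and let $B(u,v)=Q(u+v)-Q(u)-Q(v)$. Put $G=SO(V)$, $\mathbf G=SO(\mathbf V)$ and $\mathcal C=\{x\in V:Q(x)=0\}$. Groups act on functions by $(gf)(x)=f(g^{-1}x)$. Fix a representative vector for each point of $Q(6,q)$.

For a $\mathbb Z_q$-valued function $\mu$ on the points, write $\mu(f)=\sum_x\mu(x)f(x)$, and write $\mu(U)$ for the total weight of the points in a subspace $U$. Call $\mu$ a *weighted ovoid* if, for some $\ell\in\mathbb Z_q$,
$$\mu(y^\perp)+q^2\mu(y)=\ell(q^2+1)\quad\text{for every point }y. \tag{1}$$
Summing over $y$ gives $\mu(V)=\ell(q^3+1)$. The characteristic function of an ovoid satisfies (1) with $\ell=1$.

Put $\chi_a(x)=\chi(B(a,x))$.

**Lemma 2.** *For every weighted ovoid $\mu$ and all $a,b\in\mathcal C$,*
$$\mu(\chi_a\chi_b)\equiv-q\,\chi(-B(a,b))\,\mu(\chi_a^2\chi_b^2)\pmod{q^2}.$$

*Proof.* If $a,b$ are dependent, the left side is $0$ or $\pm(\mu(V)-\mu(a^\perp))$. If they are independent and orthogonal, it is $\sum_{t\ne0}\chi(t)\mu((b-ta)^\perp)$. In both cases it is divisible by $q^2$, by (1).

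Suppose $B(a,b)\ne0$, and let $W=\langle a,b\rangle^\perp$. Let $w$ be the projection of a point $x$ to $W$. Then $Q(w)=-B(a,x)B(b,x)/B(a,b)$. The number of singular points in $W\cap x^\perp$ is $q^2+q+1+q\chi(Q(w))$, plus $q^3$ if $w=0$. Summing (1) over the singular points of $W$ gives
$$\ell(q^3+1)(q^2+q+1)+q\chi(-B(a,b))\mu(\chi_a\chi_b)+q^3\mu(\langle a,b\rangle)+q^2\mu(W)=\ell(q+1)(q^2+1)^2 .$$
Hence $\chi(-B(a,b))\mu(\chi_a\chi_b)\equiv q(\ell-\mu(W))\pmod{q^2}$. Finally,
$$\mu(\chi_a^2\chi_b^2)=\mu(V)-\mu(a^\perp)-\mu(b^\perp)+\mu(W)\equiv\mu(W)-\ell\pmod{q^2}.\qquad\square$$

## 3. Polynomials on the cone

In this section all vectors and polynomials are over $k$. We identify $v\in\mathbf V$ with the linear form $B(v,\cdot)$. Let $A=k[\mathbf V]/(Q)=\bigoplus_dA_d$, which is a normal domain. Let $T$ be the quotient of $k[\mathbf V]$ by the $p$-th powers of all linear forms.

The Lie algebra $\mathfrak{so}_7$ is spanned by the maps
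$$X_{u,v}:x\mapsto B(v,x)u-B(u,x)v,$$
which act on $A$ as derivations. Call $X=X_{u,v}$ a *long root element* if $u,v$ span a totally singular $2$-space. Then $X^2=0$ on $\mathbf V$, and the elements $g_X(s)=1+sX$, for all such $X$ and all $s\in k$, generate $\mathbf G$.

The long root elements defined over $\mathbb F_p$ span $\mathfrak{so}_7$. So the Casimir element can be written as
$$C=\sum_{i,l}\gamma_{il}X_iX_l \tag{2}$$
with $\gamma_{il}\in\mathbb F_p$ and with the $X_i$ long root elements over $\mathbb F_p$. With the usual normalisation, $C$ acts on $A_d$ as the scalar $d(d+5)$.

**Lemma 3.** *In (a) and (b), $Q$ is a nondegenerate form in $N\in\{5,7\}$ variables.*

*(a) Every nonzero $SO_N$-submodule of the forms of degree $d$ modulo $Q$ contains $a^d$ for every singular $a$.*

*(b) If $f\ne0$ is a harmonic form of degree $d<p$, and $Q^\nu$ exactly divides $f$ with $\nu\ge1$, then $p\mid 2(d-\nu)+N-2$.*

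*(c) For $d\in\{p-2,p-1\}$, the powers $a^d$ of singular vectors span $A_d$.*

*(d) For $d\le n$, multiplication by $Q^n$ is an injective map $A_d\to T$.*

*Proof.* (a) A maximal unipotent subgroup fixing $a\neq0$ fixes some $f\ne0$ in the submodule. It has a dense orbit on the projective quadric, so $f/a^d$ is constant.

(b) Write $f=Q^\nu f'$. Then $\Delta f=\nu\,(2(d-\nu)+N-2)\,Q^{\nu-1}f'+Q^\nu\Delta f'$.

(c) A nonzero functional $\xi$ on $A_d$ gives a harmonic form $v\mapsto\xi(v^d)$, which is nonzero because $d<p$. If it vanishes on the cone, then (b) applies with $1\le\nu\le d/2$. But $2(d-\nu)+5$ is odd and lies strictly between $p$ and $3p$.

(d) The map is well defined because $Q^p=0$ in $T$. The form $x_1^dQ^n$ contains the monomial $x_1^d(x_2y_2)^n$. Now apply (a) to the kernel. $\square$

Define
$$K=\operatorname{span}\{a^nb^n: Q(a)=Q(b)=B(a,b)=0\}\subseteq A_{2n},\qquad E=K^\perp\subseteq A_{2n}^* .$$
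For $\xi\in A_{2n}^*$, put $\Lambda_\xi(a,b)=\xi(a^nb^n)$, viewed as an element of the domain $A\otimes A$. By Lemma 3(c), $\Lambda_\xi$ determines $\xi$.

**Lemma 4.** *(a) For $\xi\in E$ we have $\Lambda_\xi=B^{h+1}R_\xi$ for a unique $R_\xi\in A_m\otimes A_m$.*

*(b) Let $a,a'$ be singular with $B(a,a')=1$, and let $W=\langle a,a'\rangle^\perp$. Define a functional $\tau$ on $S^{2m}W$ by $\tau(w^{2m})=(-Q(w))^m$. For $\xi\in E$ and $\varphi\in S^{n-i}W$,*
$$\xi(a^na'^{\,i}\varphi)=\begin{cases}0&\text{if }i=0,1,\\ R_\xi(a,a)\,\tau(\varphi)&\text{if }i=2.\end{cases}$$

*(c) The map $E\to A_{2m}$ sending $\xi$ to the form $a\mapsto R_\xi(a,a)$ is injective.*

*Proof.* Fix $a,a',W$ as in (b). We first show that
$$a^pA_{p-2}\subseteq K. \tag{3}$$
The space $\{\varphi\in A_{p-2}:a^p\varphi\in K\}$ contains $a^{p-2}$. It is stable under $\mathfrak{so}_7$, because derivations kill $a^p$. Since $g_X(s)$ acts on $A_{p-2}$ as $\sum_{i<p}s^iX^i/i!$, the space is stable under $\mathbf G$. Lemma 3(c) now gives (3).

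Let $v_1,\dots,v_5$ be a $B$-orthonormal basis of $W$, so that $\sum v_l^2=-2aa'$ in $A$. The singular vectors $b$ with $B(a,b)=1$ are the vectors $b=a'+w-Q(w)a$ with $w\in W$. For $\xi\in E$, (3) gives
$$\Lambda_\xi(a,b)=\sum_{d=0}^n\binom nd f_d(w),\qquad f_d(w)=\xi(a^na'^{\,n-d}w^d). \tag{4}$$
By (3) and the relation $\sum v_l^2=-2aa'$, each $f_d$ is harmonic. By Lemma 3(b), if $f_d\neq0$ is divisible by $Q$, then it is exactly divisible by $Q^{d-m}$.

For $v\in W$, let $\partial_v$ be the derivation of the symmetric algebra of $W$ with $\partial_vw=B(v,w)$. Put $X_v=X_{v,a'}$. Then
$$X_v(a^na'^{\,i}\varphi)=-a^{n-1}a'^{\,i}v\varphi-a^na'^{\,i+1}\partial_v\varphi . \tag{5}$$

We claim that $Q\mid f_d$ for all $\xi\in E$ and all $d>m$. For $d=n$ this follows from the definition of $K$. Let $m<d<n$, and assume the claim for $d+1$. Then $Q^2\mid f_{d+1}$, so the derivatives of $f_{d+1}$ vanish at every singular $w\in W$. With $i=n-d-1$, this means that $a^na'^{\,i}vw^d\in K$ for all $v\in W$. By (5), $K$ then contains
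$$X_w(a^na'^{\,i}vw^d)-X_v(a^na'^{\,i}w^{d+1})=d\,B(v,w)\,a^na'^{\,n-d}w^d .$$
Hence $f_d(w)=0$ for singular $w$, which proves the claim.

(a) By the claim, $f_d=0$ for $d>2m$. For $m<d\le2m$, $f_d$ is $Q^{d-m}$ times a form of degree $2m-d$. As $Q(w)=-B(a',b)$, the expression (4) is a polynomial of degree at most $m$ in $b$. Thus $\Lambda_\xi(a,\cdot)=a^{h+1}R_\xi(a,\cdot)$ with $R_\xi(a,\cdot)\in A_m$.

Multiplication by $a^{h+1}$ is injective for each singular $a\ne0$. By Cramer's rule, $R_\xi(a,\cdot)$ is therefore a regular function of $a$ on the punctured cone. It is homogeneous of degree $m$, and it is a polynomial because $A$ is normal.

(b) We have $f_n=f_{n-1}=0$. Comparing terms of degree $2m$ in (4) gives $f_{2m}(w)=R_\xi(a,a)(-Q(w))^m$. The result follows because the powers $w^d$ span $S^dW$ for $d<p$.

(c) The kernel $E_0$ is a $\mathbf G$-submodule. By (b), it kills $a^na'^{\,n-d}S^dW$ for $d\ge2m$. For $\varphi\in S^dW$ and $i=n-d-1$, formula (5) gives
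$$\sum_lX_{v_l}(a^na'^{\,i}v_l\varphi)=-(d+3)\,a^na'^{\,i+1}\varphi .$$
For $0\le d<2m$ we have $d+3\ne0$ in $k$. By downward induction, every $f_d$ vanishes for $\xi\in E_0$. As $a$ was arbitrary, $\Lambda_\xi=0$. $\square$

**Lemma 5.** *For $r\in\{h,h+1\}$, the map*
$$A_{2n}^*\to T\otimes T,\qquad \xi\mapsto Q(a)^nQ(b)^nB(a,b)^r\Lambda_\xi(a,b)$$
*has kernel $E$.*

*Proof.* The kernel contains $E$, by Lemma 4(a) and because $B^p=0$ in $T\otimes T$. It is a $\mathbf G$-submodule, and $K$ is generated as a $\mathbf G$-module by $y_1^{2n}$ and $y_1^ny_2^n$. So it suffices to show that the kernel kills these two monomials.

Each of them spans a one-dimensional weight space of $A_{2n}$ for the diagonal torus. It therefore suffices to show that the two functionals "coefficient of $y_1^ny_l^n$", for $l=1,2$, are not in the kernel.

Write $\alpha_i,\alpha_i'$ for the $x_i$- and $y_i$-coordinates of $a$, and $\beta_i,\beta_i'$ for those of $b$. The image of the $l$-th functional contains the monomial
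$$(\alpha_1\beta_l)^n(\alpha_2\beta_2')^r(\alpha_3\alpha_3'\beta_3\beta_3')^n$$
with coefficient $1$, as one sees by setting all other variables to zero. This monomial is nonzero in $T\otimes T$. $\square$

## 4. Digits and types

Indices $j$ now lie in $\mathbb Z/e$. Write $x^{(j)}$ for the coordinatewise $p^j$-th power of $x$. In $\mathbb Q^{\mathbb Z/e}$, let $\varepsilon_j$ be the standard basis vectors, $\mathbf 1_S=\sum_{j\in S}\varepsilon_j$, and $\mathbf 1$ the all-ones vector. The symbols $c,c',c''$ denote vectors of nonnegative integers, and $|c|=\sum c_j$. Inequalities between vectors are componentwise.

A *multiform* $\varphi$ is a polynomial in $e$ groups of variables that is homogeneous of some degree $d_j$ in group $j$. It defines the function
$$\langle\varphi\rangle(x)=\varphi(x^{(0)},\dots,x^{(e-1)})$$
of a vector $x$ over $\mathbb F_q$. If $\varphi$ has coefficients in $\mathbb Z_q$, we substitute the Teichmüller lifts of the coordinates. We write $Q_j$ for $Q$ in the variables of group $j$.

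The *type* $s$ of $\varphi$ is given by
$$s_j=\frac1{q-1}\sum_{i=0}^{e-1}p^id_{j+i},\qquad\text{equivalently}\qquad d_j=ps_{j+1}-s_j .$$
Types add under multiplication. In a monomial, one may replace one factor from group $j$ by the $p$-th power of the corresponding variable of group $j-1$. This *trade* leaves the function unchanged and adds $\varepsilon_j$ to the type.

For $\varphi\in k[\mathbf V]_{5n}$, let $\int\varphi$ denote the coefficient of $(x_1y_1x_2y_2x_3y_3z)^n$ in $Q^n\varphi$. Note that $\int\varphi\psi=0$ for all $\psi$ of complementary degree if and only if $Q^n\varphi=0$ in $T$. For $a\in\mathcal C$, put $a^{[n]}=\bigotimes_j(a^{(j)})^n\in A_n^{\otimes e}$. Then $\langle a^{[n]}\rangle(x)=B(a,x)^{q-1}$.

**Lemma 6.** *(a) If $\varphi$ is a monomial over $\mathbb Z_q$ of type $s$, and some $s_j<7$, then $q$ divides $\sum_{x\in V}\langle\varphi\rangle(x)$.*

*(b) Let $\varphi=\bigotimes_j\varphi_j$ be a multiform over $k$ of type $s$. Then $\sum_{x\in\mathcal C}\langle\varphi\rangle(x)$ is $0$ if some $s_j<5$, and is $\prod_j\int\varphi_j$ if $s=5\cdot\mathbf 1$.*

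*(c) For $d\le n$, a nonzero element of $A_d^{\otimes e}$ defines a nonzero function on $\mathcal C$.*

*(d) The elements $a^{[n]}$ with $a\in\mathcal C$ span $A_n^{\otimes e}$.*

*Proof.* The sum of a monomial over $V$ is a product of seven sums $\sum_t[t]^N$. Such a sum is $q-1$ if $N$ is a positive multiple of $q-1$, and is $0$ or $q$ otherwise. In the first case, the part of the monomial in that coordinate has a type with positive integer entries. This proves (a).

It also shows that the only monomial of type $7\cdot\mathbf 1$ with nonzero sum modulo $p$ is the one with all exponents equal to $n$, whose sum is $-1$. Part (b) follows, since over $k$ the indicator function of $\mathcal C$ is $1-\langle\prod_jQ_j^n\rangle$.

By Lemma 3(d), the pairing $\int\varphi\psi$ has zero left kernel on $A_d$. The same holds for its $e$-th tensor power, so (b) gives (c).

For (d), let $\xi$ be a functional killing every $a^{[n]}$. By (c), $\xi(\bigotimes_j a_j^n)=0$ for all singular $a_0,\dots,a_{e-1}\in\mathbf V$. Hence $\xi=0$ by Lemma 3(c). $\square$

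**Lemma 7.** *Let $1\le N\le q-1$, and let $s$ be the type whose degrees $d_j$ are the base-$p$ digits of $N$. The function $[t_1+\dots+t_r]^N$ on $\mathbb F_q^r$ is a $\mathbb Z_q$-linear combination of functions $p^{|c|}\langle\varphi\rangle$, where $\varphi$ is a monomial of type $s+c$. For $N=p^j$, the part with $c=0$ can be taken to be $\sum_i[t_i]^{p^j}$.*

*Proof.* We have $[\sum t_i]^N=\lim_{\nu\to\infty}(\sum[t_i])^{Nq^\nu}$. Expand the right side by the multinomial theorem. In a given term, write the $r$ exponents in base $p$, and assign the digits in positions congruent to $j$ modulo $e$ to group $j$.

Let $c_j$ be the total carry into those positions when the exponents are added. The term has degree $d_j+pc_{j+1}-c_j$ in group $j$, so it has type $s+c$. By Kummer's theorem its coefficient has valuation $|c|$. Submodules of a finitely generated $\mathbb Z_q$-module are closed, so both assertions pass to the limit. $\square$

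If $M_0,\dots,M_{e-1}$ are rational $\mathbf G$-modules, we let $g\in G$ act on $\bigotimes_iM_i$ as $\bigotimes_ig^{(i)}$. For a long root element $X$ over $\mathbb F_p$, put
$$\widehat X^{\,j}=-\sum_{s\in\mathbb F_q^*}[s]^{-p^j}g_X(s)\in\mathbb Z_q[G].$$
Following (2), put $C_j=\sum\gamma_{il}\widehat X_i^{\,j}\widehat X_l^{\,j}\in\mathbb Z_q[G]$.

**Lemma 8.** *Suppose that every $g_X(s)$ acts on $M_i$ as a polynomial in $s$ of degree at most $\nu_i$, and that $\sum_{i=0}^{e-1}p^i\nu_{j+i}\le q-1$. Then $C_j$ acts on $\bigotimes_iM_i$ as $C$ on the factor $M_j$.*

*Proof.* For $s\in\mathbb F_q$, the element $g_X(s)$ acts on the tensor product as a polynomial of degree at most $q-1$ in $s^{p^j}$. The operator $\widehat X^{\,j}$ extracts its linear coefficient, which is $X$ acting on $M_j$. $\square$

For subquotients of $k[\mathbf V]_d$ one may take $\nu_i=d$. For $A_{2n}/K=E^*$ one may take $\nu_i=2m=p-3$, by Lemma 4(c).

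## 5. The modular equality

For a weighted ovoid $\mu$ with reduction $\bar\mu$ modulo $p$, define a functional on $A_{2n}^{\otimes e}$ by
$$\lambda(\varphi)=\sum_x\bar\mu(x)\langle\varphi\rangle(x).$$

**Theorem 9.** *For every weighted ovoid, $\lambda\in E^{\otimes e}$. Equivalently,*
$$\sum_x\bar\mu(x)\prod_j\big(B(a_j,x^{(j)})\,B(b_j,x^{(j)})\big)^{p-1}=0$$
*whenever all $a_j,b_j\in\mathbf V$ are singular and $B(a_j,b_j)=0$ for at least one $j$.*

*Proof.* For $S\subseteq\mathbb Z/e$, let $K_S\subseteq A_{2n}^{\otimes e}$ be the tensor product with factor $K$ at each $j\in S$ and $A_{2n}$ elsewhere. We show that $\lambda(K_S)=0$ for every nonempty $S$, by downward induction on $|S|$. The case $|S|=1$ is the theorem.

Fix $S\ne\emptyset$. By induction, $\lambda$ induces a functional on
$$D_S=K_S\Big/\sum_{j\notin S}K_{S\cup\{j\}}=\bigotimes_{j\in S}K\otimes\bigotimes_{j\notin S}(A_{2n}/K).$$
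Put $S'=S+1$ and $\sigma=\frac12\mathbf 1+\mathbf 1_{S'}$. For monomials $\psi,\psi'$ of type $5\cdot\mathbf 1-\sigma$, define
$$\kappa_{\psi,\psi'}=\sum_{a,b\in\mathcal C}\langle\psi\rangle(a)\,\langle\psi'\rangle(b)\,\chi(B(a,b))\,a^{[n]}b^{[n]}\in A_{2n}^{\otimes e},
\qquad
y_\psi=\sum_{a\in\mathcal C}\langle\psi\rangle(a)\,\chi_a .$$
The first sum is taken over $k$. The second is a $\mathbb Z_q$-valued function on $\mathcal C$. Applying Lemma 2 to the pairs $(ga,gb)$ shows that, for every $\zeta\in\mathbb Z_q[G]$,
$$q^{-1}\mu\big(\zeta\cdot(y_\psi y_{\psi'})\big)\ \text{ lies in }\mathbb Z_q\text{ and reduces to }\ -\chi(-1)\,\lambda(\zeta\kappa_{\psi,\psi'}). \tag{6}$$
We will show that the $\kappa_{\psi,\psi'}$ span $D_S$. We will then find a $\zeta$ that acts on $D_S$ as a nonzero scalar and makes $\zeta\cdot(y_\psi y_{\psi'})$ divisible by $pq$.

**Step 1. The elements $\kappa_{\psi,\psi'}$ lie in $K_S$ and span $D_S$.**

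For $\xi=\bigotimes_j\xi_j$ with $\xi_j\in A_{2n}^*$, we have
$$\xi(\kappa_{\psi,\psi'})=\sum_{a,b\in\mathcal C}\langle\psi\rangle(a)\langle\psi'\rangle(b)\prod_j(B^h\Lambda_{\xi_j})(a^{(j)},b^{(j)}).$$
The product over $j$ has type $\frac32\mathbf 1$ in each of $a$ and $b$. If $\xi_j\in E$, then $B^h\Lambda_{\xi_j}=B^pR_{\xi_j}$. We may then replace the factor $B^p$ in group $j$ by a factor $B$ in group $j+1$, which lowers both types by $\varepsilon_{j+1}$.

If this happens for some $j\in S$, the type of the summand in $a$ has entry $\frac72+\frac12<5$ at $j+1$. The sum then vanishes by Lemma 6(b). Hence $\kappa_{\psi,\psi'}\in K_S$.

Now suppose that $\xi_j\in E$ for all $j\notin S$, and make the replacement for exactly these $j$. The product then has type $\sigma$. Put $\delta_j=0$ for $j\in S'$ and $\delta_j=1$ otherwise. Lemma 6(b) gives
$$\xi(\kappa_{\psi,\psi'})=\prod_j\iint\psi_j(a)\psi_j'(b)F_j(a,b),\qquad
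F_j=\begin{cases}B^{h+\delta_j}\Lambda_{\xi_j}&j\in S,\\ B^{\delta_j}R_{\xi_j}&j\notin S.\end{cases}$$
Here the $\psi_j,\psi_j'$ range independently over all monomials of the complementary degree. The $j$-th pairing has zero kernel on $A_{2n}^*/E$ if $j\in S$, by Lemma 5. It has zero kernel on $E$ if $j\notin S$, by Lemma 3(d). The tensor product of these pairings therefore has zero kernel on $D_S^*$, as required.

**Step 2. Divisibility of $y_\psi$.**

Let $P(s)$ be the module of functions $\langle\varphi\rangle$ on $\mathcal C$, where $\varphi$ is a multiform over $\mathbb Z_q$ of type $s$. It is zero if some degree $ps_{j+1}-s_j$ is negative. We claim that
$$y_\psi\in\sum_{c\ge\mathbf 1_{S'}}p^{|c|}P(\tfrac12\mathbf 1+c). \tag{7}$$
Write
$$y_\psi(x)=\sum_{a\in V}\big(1-[Q(a)]^{q-1}\big)\,\langle\psi\rangle(a)\,[B(a,x)]^{(q-1)/2}$$
and apply Lemma 7.

- The first factor is a combination of terms $p^{|c|}$ times a monomial in $a$ of type at most $2(\mathbf 1+c)$.
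- The last factor is a combination of terms $p^{|c'|}$ times a monomial in $a$ times a monomial in $x$, both of type $\frac12\mathbf 1+c'$.

Fix one term from each factor. By Lemma 6(a), either the sum over $a$ contributes a factor $q$, or
$$2(1+c_j)+(5-\sigma_j)+\tfrac12+c_j'\ge7\quad\text{for all }j.$$
In the latter case, $c_j+c_j'\ge1$ for all $j\in S'$. In both cases the coefficient of the monomial in $x$ is divisible by $p^{|c''|}$, where $c''=\max(c',\mathbf 1_{S'})$.

A monomial of type $s\ge\frac12\mathbf 1$ with $s_j=\frac12$ has $d_j\ge h\ge1$. So trades give $P(\frac12\mathbf 1+c')\subseteq P(\frac12\mathbf 1+c'')$. This proves (7).

**Step 3. A chain of $G$-stable lattices.**

For $J\subseteq\mathbb Z/e$ disjoint from $S'$, let $L_J$ be the $\mathbb Z_q$-span of the functions
$$p^{|c|}\Big\langle\varphi\prod_{i\in J,\ c_i=0}Q_i\Big\rangle \tag{8}$$
on $\mathcal C$, where $c\ge2\cdot\mathbf 1_{S'}$ and the multiform in brackets has type $\mathbf 1+c$. These lattices decrease as $J$ grows. By (7), $y_\psi y_{\psi'}\in L_\emptyset$. Each $\langle Q_i\rangle$ is divisible by $p$ on $\mathcal C$, so
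$$\text{every function in }L_J\text{ is divisible by }p^{2|S|+|J|}. \tag{9}$$

Let $g\in G$, and let $\varphi$ have type $s$. Applying Lemma 7 with $N=p^j$ to each variable of group $j$ gives
$$g\langle\varphi\rangle\in\langle\varphi^g\rangle+\sum_{c\ne0}p^{|c|}P(s+c),$$
where $\varphi^g$ has type $s$ and reduces to $g\varphi$ modulo $p$.

Take $\varphi=Q_i$. Then $s_i=2/(q-1)$, and this value forces degree $2$ in group $i$ and degree $0$ in the other groups. So every nonzero term with $c\ne0$ has $c_i\ge1$. Moreover $\langle Q_i^g-Q_i\rangle\in pP(s)\subseteq pP(s+\varepsilon_i)$, by a trade. Hence
$$g\langle Q_i\rangle\in\langle Q_i\rangle+\sum_{c:\ c_i\ge1}p^{|c|}P(s+c).$$
It follows that $g$ sends (8) to the same expression with $\varphi^g$ in place of $\varphi$, plus generators of $L_J$ with larger $|c|$. In particular, the span $L_J^\nu$ of the generators with $|c|\ge\nu$ is $G$-stable for every $\nu$.

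**Step 4. If $j\notin S'\cup J$, then some power of $C_j+4$ maps $L_J$ into $L'=L_{J\cup\{j\}}$.**

Generators (8) with $c_j\ge1$ lie in $L'$. For those with $c_j=0$, the multiform in brackets satisfies $\sum_ip^id_{j+i}=q-1$. Its total degree $(p-1)(e+|c|)$ is therefore bounded. So $L_J^\nu\subseteq L'$ for large $\nu$, and it suffices to show that $C_j+4$ kills each quotient
$$(L_J^\nu+L')/(L_J^{\nu+1}+L').$$

Fix $c$ with $c_j=0$ and $|c|=\nu$. Consider the map sending $\varphi$ to the class of (8) in this quotient. The degree of $\varphi$ in group $j$ is $d=p(1+c_{j+1})-1$. The map kills multiples of $Q_j$ by the definition of $L'$. It also kills multiples of $p$: a trade in group $j$ turns $p$ times (8) into a generator for $c+\varepsilon_j$.

By Step 3, we obtain a $G$-equivariant map from a tensor product of spaces of forms over $\mathbb F_q$, whose $j$-th factor is the space of forms of degree $d$ modulo $Q$. The type of $\varphi$ has $j$-th entry at most $1$, so Lemma 8 applies. Thus $C_j$ acts on this tensor product as $d(d+5)=-4$. The images of these maps span the quotient, which proves Step 4.

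**Step 5. Conclusion.**

Apply Step 4 successively to all $j\notin S'$. We obtain a product $\zeta$ of powers of the elements $C_j+4$, $j\notin S'$, such that by (9) the function $\zeta\cdot(y_\psi y_{\psi'})$ is divisible by $p^{2|S|+e-|S|}$. As $S\neq\emptyset$, it is divisible by $pq$. By (6), $\lambda(\zeta\kappa_{\psi,\psi'})=0$.

If $j\notin S'$, then the factor of $D_S$ at $j-1$ is $A_{2n}/K$. Lemma 8 applies to $D_S$, because
$$\sum_{i=0}^{e-2}2n\,p^i+(p-3)p^{e-1}=(p-1)p^{e-1}-2<q .$$
So $C_j$ acts on $D_S$ as $2n(2n+5)=-6$, and $\zeta$ acts as a power of $-2$. By Step 1, $\lambda$ vanishes on $D_S$. This completes the induction. $\square$

## 6. Proof of Theorem 1

Suppose that $\mathcal O$ is an ovoid, and let $\lambda$ be the functional of its characteristic function.

### 6.1 Passing to a quotient

For $b\in\mathcal C$ we have $\sum_{x\in\mathcal O}B(b,x)^{q-1}=|\mathcal O|-|\mathcal O\cap b^\perp|=0$ in $k$. By Lemma 6(d),
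$$\sum_{x\in\mathcal O}\langle\varphi\rangle(x)=0\quad\text{for all }\varphi\in A_n^{\otimes e}. \tag{10}$$
This recovers the "1 mod $p$" theorem of [1, 2] for $Q(6,q)$.

By Theorem 9 and Lemma 4(a), there is an $R\in(A_m\otimes A_m)^{\otimes e}$ such that
$$\lambda\Big(\bigotimes_ja_j^nb_j^n\Big)=R(\mathbf a,\mathbf b)\prod_jB(a_j,b_j)^{h+1}$$
for all tuples $\mathbf a=(a_j)$ and $\mathbf b=(b_j)$ of singular vectors. Clearly $R(\mathbf a,\mathbf b)=R(\mathbf b,\mathbf a)$. As an argument of $R$, a vector $x\in\mathcal C$ stands for the tuple $(x^{(j)})$.

Distinct points of $\mathcal O$ are not orthogonal. So for $x\in\mathcal O$, equation (10) gives $\lambda(x^{[n]}\varphi)=-\langle\varphi\rangle(x)$. Therefore
$$R(x,\mathbf b)=-\prod_jB(x^{(j)},b_j)^m\qquad(x\in\mathcal O). \tag{11}$$
In particular $\lambda\ne0$. By Lemmas 4(c) and 6(c), there is an $a\in\mathcal C$ with
$$\rho:=-R(a,a)\ne0 .$$

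Replacing $\mathcal O$ by an image under $G$, we may assume that $a$ is defined over $\mathbb F_p$. Choose $a'$ and $W$ over $\mathbb F_p$ as in Lemma 4(b). Let $Y=\mathcal O\cap a^\perp$, so that $|Y|\le q^2+1$ by (1). Write vectors of $a^\perp$ as $ta+u$ with $u\in W$. Then $t$ is the linear form $a'$, and $U_d:=S^dW$ is the space of forms of degree $d$ in $u$.

By (10), $\sum_{x\in Y}\langle\varphi\rangle(x)=-\lambda(a^{[n]}\varphi)$ for $\varphi\in A_n^{\otimes e}$. So for $\varphi_j\in U_{n-i_j}$, Lemma 4(b) gives
$$\sum_{ta+u\in Y}\ \prod_jt^{\,i_jp^j}\varphi_j(u^{(j)})=
\begin{cases}0&\text{if some }i_j<2,\\ \rho\prod_j\tau(\varphi_j)&\text{if all }i_j=2.\end{cases} \tag{12}$$
These are the moments of the ovoid induced in $a^\perp/a$, weighted by powers of $t$.

### 6.2 The primes 5 and 7

Here $1\le m\le2$. By (11), $R(a,x)=0$ for every $x\in Y$. The multiform $R\big(a,(t_ja+u_j)_j\big)$ has degree $m$ in each group, and its coefficient of $\prod_jt_j^m$ is $-\rho$.

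Choose $\varphi\in U_{2m}$ with $\tau(\varphi)=1$. Multiply the multiform by $\prod_jt_j^{2-m}\varphi(u_j)$ and sum the resulting function over $Y$. The sum is $0$. On the other hand, every term except the one coming from $\prod_j t_j^m$ has some $t_j$-degree below $2$. By (12), the sum is therefore $-\rho^2$, a contradiction.

### 6.3 A rank inequality

**Lemma 10.** *Let $M(t,u)$ be a matrix of forms of degree $n$ that has rank at most $r$ at every $(t,u)$ over $k$. Let $M_0$ be obtained by applying $\tau$ to the coefficient of $t^2$ in each entry. Then*
$$(\operatorname{rank}M_0)^e\le r^e(q^2+1).$$

*Proof.* For every $\epsilon\in k$, the matrix
$$\sum_{ta+u\in Y}\ \bigotimes_jM(\epsilon t^{p^j},u^{(j)})$$
has rank at most $r^e|Y|$. By (12), it equals $\epsilon^{2e}\big(\rho M_0^{\otimes e}+\epsilon M_1(\epsilon)\big)$ for a polynomial matrix $M_1$. The minors of the bracketed matrix of size greater than $r^e|Y|$ vanish for all $\epsilon\ne0$, and hence also for $\epsilon=0$. $\square$

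**Lemma 11.** *The functional $\tau$ kills multiples of $Q$. For $d\le m$, the pairing $\tau(\varphi\varphi')$ on $U_d\times U_{2m-d}$ has left kernel $QU_{d-2}$. Its rank is therefore*
$$H_d=\tfrac16(d+1)(d+2)(2d+3).$$

*Proof.* In five variables, $\Delta Q^m=m(2m+3)Q^{m-1}=0$. This gives the first assertion.

If the left kernel were larger, Lemma 3(a) would show that it contains $w^d$ for a singular $w\neq0$. But the coefficient of $s^d$ in $\tau((w'+sw)^{2m})$ is $(-1)^m\binom mdB(w,w')^dQ(w')^{m-d}$, which is nonzero for general $w'$. $\square$

### 6.4 The primes $p\ge13$

Take $M=(\varphi\varphi')$, where $\varphi,\varphi'$ run over the monomials of degree $m+1$ in $(t,u)$. Then $r=1$. The nonzero blocks of $M_0$ correspond to the $t$-degrees $(0,2)$, $(1,1)$ and $(2,0)$. By Lemma 11 and because $m\ge5$,
$$\operatorname{rank}M_0=H_m+2H_{m-1}=\tfrac{m+1}2(2m^2+3m+2)\ge6m^2+9m+6\ge(2m+3)^2+2=p^2+2 .$$
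Since $(p^2+2)^e>q^2+1$, this contradicts Lemma 10.

### 6.5 The prime 11

By [13] or [2], we may assume $e\ge2$. Here $m=4$, $H_3=30$ and $H_4=55$. We construct a matrix with $r=3$ and $\operatorname{rank}M_0\ge364$. Lemma 10 then gives $364^e\le363^e+3^e$, which is false for $e\ge2$.

Choose coordinates on $W$ over $k$ with $Q=\sum_{i=1}^5u_i^2$. Expanding the definition of $\tau$ shows that it kills every monomial with an odd exponent. It also shows that, up to a common nonzero factor,
$$\tau\Big(\prod_iu_i^{2\beta_i}\Big)=\prod_i(2\beta_i-1)!! .$$
Let $\omega_1,\dots,\omega_5\in k^3$ be
$$(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,2,3),\quad(-2,-3,-4).$$
They span $k^3$, sum to zero, and are pairwise independent. Put $\theta=(\theta_1,\theta_2,\theta_3)=\sum_iu_i^2\omega_i$.

Index the rows and columns of $M$ by the following triples of degree $5$, where $f,f',\varphi$ run over bases of the indicated spaces. Each entry of $M$ is the dot product of its row and column triples.

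| Block | Rows | Columns |
|---|---|---|
| 1 | $\theta\times f$, $\ f\in U_3^3$ | $t^2f'$, $\ f'\in U_3^3$ |
| 2 | $tf$, $\ f\in U_4^3$ | $tf'$, $\ f'\in U_4^3$ |
| 3 | $t^2f$, $\ f\in U_3^3$ | $f'\in U_5^3$ |
| 4 | $t^3f$, $\ f\in U_2^3$ | $t^{-1}\varphi\,\theta$, $\ \varphi\in U_4$ |

Since $(\theta\times f)\cdot\theta=0$, all entries are polynomials of degree $10$. The rank of $M$ is at most $3$ where $t\ne0$, and hence everywhere. The power $t^2$ occurs only in the diagonal blocks, so $M_0$ is block diagonal.

*Blocks 2 and 3* have ranks $3\cdot55=165$ and $3\cdot30=90$, by Lemma 11.

*Block 4* has rank equal to the dimension of the image of $\sum_i\theta_iU_2$ in $U_4/QU_2$. The quadrics $Q,\theta_1,\theta_2,\theta_3$ are four independent linear forms in $u_1^2,\dots,u_5^2$, so they form a regular sequence. The quotient by them has Hilbert series $(1+s)^4/(1-s)$, and so has dimension $16$ in degree $4$. The rank of the block is $55-16=39$.

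*Block 1* is the form $\tau((\theta\times f)\cdot f')$ on $(U_3/QU_1)\otimes k^3$. For monomials $\varphi,\varphi'$ and vectors $v,v'\in k^3$, its value on $(\varphi v,\varphi'v')$ is $\det(\tau(\theta\varphi\varphi'),v,v')$. It splits into orthogonal summands according to the parities of the exponents.

Ten summands correspond to the squarefree monomials $\varphi=u_iu_ju_l$. For these, $\tau(\theta\varphi^2)=2(\omega_i+\omega_j+\omega_l)\ne0$, so each has rank $2$.

The other five summands have dimension $12$. For fixed $i$, the corresponding one uses the four monomials $\varphi_l=u_iu_l^2$ with $l\ne i$. Put $\eta_l=\omega_l+\omega_i/2$. These four vectors are nonzero and sum to $\omega_i$, so they span $k^3$. The formula for $\tau$ gives
$$\tau(\theta\varphi_l\varphi_{l'})=2(\eta_l+\eta_{l'}+4\delta_{ll'}\eta_l).$$
Suppose that $\sum_l\varphi_lv_l$ is in the radical. Put $F=\sum_lv_l$ and $F'=\sum_l\eta_l\times v_l$. Then
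$$\eta_l\times(F+4v_l)+F'=0\quad\text{for each }l .$$
So $F'$ is orthogonal to every $\eta_l$, and $F'=0$. Hence $F+4v_l=s_l\eta_l$ for some scalars $s_l$. Summing over $l$ gives $8F=\sum_ls_l\eta_l$, so the four scalars determine all the $v_l$.

Moreover $0=4F'=-\omega_i\times F$. Since $(s_l)\mapsto F$ is onto $k^3$, this imposes two independent linear conditions on the $s_l$. The radical has dimension at most $2$, so the summand has rank at least $10$.

Block 1 therefore has rank at least $20+50=70$, and
$$\operatorname{rank}M_0\ge70+165+90+39=364 .$$
This completes the proof of Theorem 1. $\blacksquare$
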